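\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\huge\bf On the Coulomb gap in\bigskip\\ the Efros--Shklovskii model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
The Efros--Shklovskii bound is proved for the ground state of the
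three-dimensional lattice Coulomb glass with a uniform background and Gaussian
site energies. For every strength of the disorder, the single-particle density
of states in the thermodynamic limit is at most $CE^2$ near the Fermi level.
The constant $C$ is absolute.

The classical stability argument does not prove this bound, because it allows
clusters of levels on one side of the Fermi level. We use instead the
confinement of the charge: a region of size $r$ can be recharged only $O(r)$
times while an external potential changes by one. Independent site energies
provide no such potential directly, and we extract it from the charges frozen in
deep levels. Owing to an infrared divergence, only neutral variations of these
charges are directly available, so the construction requires two scales.
\end{abstract}

\section{Introduction}

We consider localized electrons on the sites of $\Lambda=\Z^3\cap[0,L)^3$. Each
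site carries an ion of charge $K\in(0,1)$ and at most one electron. The energy
of a configuration $n\in\{0,1\}^\Lambda$ is
\begin{equation}\label{H}
H(n)=\sum_{x\in\Lambda}\phi_xn_x
+\frac12\sum_{x\ne y}\frac{(n_x-K)(n_y-K)}{|x-y|}.
\end{equation}
This is the lattice model of Efros and Shklovskii \cite{ES,Ef}, also called the
Coulomb glass. The levels $\phi_x$ are random, and we assume the following.
\begin{equation}\label{cond}
\mbox{\bf Condition I.}\qquad
\phi_x=\bar\phi_x+W\gamma_x,\qquad W>0,\qquad |\bar\phi_x|\le M.\qquad
\end{equation}
Here the $\bar\phi_x$ are nonrandom. The letter $\gamma$, with any indices,
always denotes independent standard normal variables. The usual case is
$\bar\phi_x=-\mu$, where $\mu$ is the chemical potential.

The ground state $n$ is the minimizer of \eqref{H}. It is unique almost surely.
Its single-particle energies are
\begin{equation}\label{Ex}
E_x=\phi_x+h_x,\qquad h=G(n-K\one_\Lambda),\qquad
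(Gq)_x:=\sum_{y\ne x}\frac{q_y}{|x-y|}.
\end{equation}
For any other configuration $n+q$ we have
\begin{equation}\label{exc}
H(n+q)-H(n)=\sum_xE_xq_x+\frac12\sum_xq_x(Gq)_x .
\end{equation}
Hence $E_x\le0$ at occupied sites and $E_x\ge0$ at empty ones, so the Fermi
level is zero. We call a site {\it $\ve$-soft} if $|E_x|\le\ve$. The
{\it density of states} $g_L$ is defined by
\[
\int_Ig_L(E)\,dE=\frac1{|\Lambda|}\sum_{x\in\Lambda}\PP(E_x\in I),
\qquad I\subset\R .
\]

Without the interaction, $g_L$ would be bounded below near zero. Efros and
Shklovskii \cite{ES} predicted in 1975 that the interaction opens the
{\it Coulomb gap}
\begin{equation}\label{ESb}
\limsup_{L\to\infty}g_L(E)\le CE^2\qquad\mbox{for small }|E|,
\end{equation}
with a constant independent of the disorder. This prediction underlies their law
of hopping conduction. Their argument is that, by \eqref{exc}, an occupied
$\ve$-soft site and an empty one are at least $1/(2\ve)$ apart. If the soft
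sites of both kinds are evenly spread, their concentration is therefore
$O(\ve^3)$. However, this inequality puts no restriction on two sites of the
same kind, and in simulations such sites do form clusters \cite{DLR}.

In the present paper we prove \eqref{ESb} for all $K$, $W$ and $M$, with an
absolute constant $C$. We also show that the clusters stay bounded: the number
of $\ve$-soft sites in a cube of side $1/\ve$ has a tail bound independent of
$\ve$.
\smallskip

We take the general theme of charge neutrality from Komech's construction of
crystal ground states \cite{K}.
There the Coulomb energy of a cell has an infrared divergence unless the cell is
neutral. This has two consequences. The electrons cannot escape, since the
charge left behind confines them \cite[Section 3.2]{K}. On the other hand, the
energy can be varied only along specially built neutral paths
\cite[Section 3.4]{K}. Both have analogues in our proof, which has three steps.
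\smallskip

I. We prove a pointwise confinement bound. It shows that an external potential
of height one and width $r$ moves only $O(r)$ units of charge. A soft site
announces the next change of this charge by one unit. So if the height of the
potential is random, then a cube of side $r$ contains an $\ve$-soft site with
probability $O(\ve r)$. For distant cubes these bounds multiply.
\smallskip

II. The levels \eqref{cond} contain such a random potential only with the height
$r^{-3/2}$. This is the main difficulty. We overcome it by means of deep levels.
Their occupation numbers are frozen, so they act on the other sites as random
external charges. A change $q$ of these charges has the same effect as a shift
of the levels by $Gq$. The Gaussian cost of this shift is
\begin{equation}\label{IR}
\sum_x(Gq)_x^2,\qquad\mbox{with the infrared part}\quad
\int_{|k|<1}\frac{|\hat q(k)|^2}{|k|^4}\,dk ,
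\end{equation}
which is finite only for neutral $q$. Therefore we start with frozen dipoles,
and show that they generate a Gaussian polarization. This polarization screens a
frozen unit charge and removes the divergence. Then the unit charges generate
the required random potential.
\smallskip

III. The ground state does not change when some $|E_x|$ is increased. Hence a
cluster of soft sites must come with a much larger cluster at a higher energy.
This gives an induction over scales with no loss in the exponent or in the order
of the constant.
\medskip

We turn to earlier work. A depletion of the density of states was proposed by
Pollak \cite{Po} and Srinivasan \cite{Sr}, and the law \eqref{ESb} is due to
\cite{ES,Ef}. Reviews can be found in \cite{MW,Sh}; the neglect of correlations
in the derivation is stated explicitly in \cite{MW}. The quadratic law is also
obtained in replica mean-field theory \cite{MP}. Simulations gave the exponents
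$2.6\pm0.2$ in \cite{MRD} and $2.01\pm0.05$ in \cite{GP}. A value below $2$,
which would contradict \eqref{ESb}, was reported in \cite{Su} and disputed in
\cite{MR}. The papers \cite{GP,MP,Su} use Gaussian levels, as we do. We know of
no published proof of \eqref{ESb}, or of any power bound for the model
\eqref{H}.

Several of our tools have known prototypes. Lemma \ref{lconf} is a lattice
version of the maximum principle for potentials \cite{La}. Averaging over a
shift of a random field with bounded response goes back to Wegner \cite{We} and
to Aizenman and Wehr \cite{AW}, and Proposition \ref{pmain} resembles Minami's
estimate \cite{Mi}. Hidden Bernoulli variables were extracted from continuous
disorder in \cite{AGKW}. The smoothing of a discrete Gaussian variable by a
continuous one is taken from lattice cryptography \cite{MiR}. The link between
screening and the recovery of integer variables from Gaussian data appears, in
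two dimensions, in \cite{GS}.
\medskip

In Section 2 we state the result and carry out step I. Sections 3 and 4 contain
step II, and Section 5 contains step III. The potential at a deep level is
estimated in the Appendix.

\section{The ground state}

A {\it cube} is a set $r(j+[0,1)^3)$, where $j\in\Z^3$ and $r=1,2,4,\dots$. The
same letter denotes the set of its lattice points. A cube is {\it interior} if
its distance to $\R^3\setminus[0,L)^3$ is at least $L^{2/3}$. We write
$N(Q,\ve)$ for the number of $\ve$-soft sites in $Q$, and
\[
\Gamma_Q(x):=\frac1{|Q|}\int_Q\frac{dz}{|x-z|}
\]
for the potential of a unit charge smeared over $Q$. The word `large' means
larger than a threshold depending on $K,W,M$. The constants $C,c>0$ may depend
on $K,W,M$ in Section 4 and in the Appendix. Elsewhere they are absolute.

\subsection{The Coulomb gap}

Our main result is the following theorem.

\begin{theorem}\label{tmain}
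There is an absolute constant $C_*$ with the following property. Let $0<K<1$,
and let condition \eqref{cond} hold. Then there exist $E_0,C_1>0$, depending on
$K,W,M$, such that for all large $L$:
\smallskip\\
i) For every interior cube $\cQ$ with a large side $R$,
\begin{equation}\label{tail}
\PP\big(N(\cQ,1/R)\ge\nu\big)\le C_*\nu^{-6},\qquad \nu\ge1 .
\end{equation}
ii) The density of states satisfies
\begin{equation}\label{gap}
g_L(E)\le C_*E^2+C_1L^{-1/3},\qquad |E|\le E_0 .
\end{equation}
\end{theorem}

\begin{remarks}
i) By conditioning, $\bar\phi$ may be any bounded random field independent of
$\gamma$. For example, the levels may be uniformly distributed up to an
arbitrarily weak Gaussian perturbation. The purely uniform distribution is not
covered, nor is the 2D lattice.
\smallskip\\
ii) We do not prove a lower bound. A quadratic one is not expected, since
many-electron excitations should deplete $g_L$ further at the lowest energies
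\cite{Ef,ESS}. Our values of $C_*$ and $E_0$ are far from realistic.
\end{remarks}

Cubes $Q_1,\dots,Q_k$ with sides $r_1,\dots,r_k$ are called {\it separated} if
\[
\dist(Q_a,Q_b)\ge30k\max(r_a,r_b),\qquad a\ne b .
\]
We deduce Theorem \ref{tmain} in Section 5 from the next proposition, which is
proved in Section 4.

\begin{pro}\label{pmain}
Let $R$ and $L$ be large, and let $\cQ$ be an interior cube of side $R$. Let
$Q_1,\dots,Q_k\subset\cQ$ be separated cubes with $R^{1/3}\le r_a\le R/16$. Then
for $0<\ve<1$,
\begin{equation}\label{prod}
\PP\big(N(Q_a,\ve)\ge1\mbox{ for all }a\big)
\le C_k\prod_{a=1}^k(\ve r_a)+R^{-20},
\end{equation}
where $C_k$ depends only on $k$.
\end{pro}

\subsection{Confinement of the charge}

For a finitely supported $q:\Z^3\to[-1,1]$, we smear each charge over a sphere
of radius $1/3$ and denote the resulting potential by
\[
V_q(z):=\sum_x\frac{q_x}{\max(|z-x|,1/3)},\qquad z\in\R^3 .
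\]

\begin{lemma}\label{lconf}
Let $m\ge0$, and let $(Gq)_x\le m$ whenever $q_x>0$. Then $V_q\le m+14$ on
$\R^3$, and $Gq\le m+17$ on $\Z^3$.
\end{lemma}

\begin{proof}
The function $V_q$ is continuous and vanishes at infinity. It is subharmonic
outside the spheres $|z-x|=1/3$ with $q_x>0$. We may assume that
$V^*:=\sup V_q>0$. Then the supremum is attained at a point $z^*$ of one of
these spheres, say with centre $x$. The function
\[
U(z):=V^*-\sum_{y\ne x}\frac{q_y}{|z-y|}
\]
is harmonic and nonnegative for $|z-x|<2/3$, and $U(z^*)=3q_x\le3$. Harnack's
inequality gives $U(z^*)\ge\frac29U(x)$. Hence $V^*=U(x)+(Gq)_x\le14+m$. The
second bound follows from $(Gq)_y=V_q(y)-3q_y$.
\end{proof}

The first consequence is that a deep level is frozen. For a function $f$ on a
subset of $\Z^3$, we set
\[
\|f\|_y:=\sup_x\frac{|f_x|}{1+|x-y|}.
\]

\begin{defin}
A {\it trap} with base $y$ is a function $q=\delta_y$ or
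$q=\delta_y-\delta_{y+\e_i}$, where $\e_1,\e_2,\e_3$ are the coordinate vectors.
The trap is {\it in the state} $\iota\in\{0,1\}$ if the occupied sites of its
support are exactly those where $(-1)^\iota q_x<0$.
\end{defin}

Thus the passage from the state $0$ to the state $1$ adds $q$ to the
configuration.

\begin{lemma}\label{lfreeze}
For every $B_*>0$ there are $A$ and $L_0$, depending on $B_*$ and $K$, with the
following property. Let $L\ge L_0$, let $q$ be a trap with base $y$ in an
interior cube, and let
\[
\|\phi-(-1)^\iota Aq\|_y\le B_* .
\]
Then in the ground state the trap is in the state $\iota$, and $|E_x|\ge1$ on
its support.
\end{lemma}

The proof is given in the Appendix.

\subsection{Variation of the energy}

Let $\cQ$ and $Q_a$ be as in Proposition \ref{pmain}. We put
$Q_a'=Q_a\pm5r_a\e_1$, choosing the sign so that $Q_a'\subset\cQ$. The $2k$
cubes $Q_a,Q_a'$ are disjoint. We will vary the levels by the potentials of
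neutral charges
\[
\psi_a:=r_a(\Gamma_{Q_a}-\Gamma_{Q_a'}).
\]
On $Q_a$ we have $\psi_a\ge1/\sqrt3-1/4$. Together with the separation, this
gives
\begin{equation}\label{psi}
|\psi_a|\le C,\qquad \psi_a\ge\frac14\ \mbox{ on }Q_a,\qquad
|\psi_b|\le\frac1{16k}\ \mbox{ on }Q_a\quad(b\ne a).
\end{equation}
For a finite set $\Omega\subset\Z^3$ and $\Phi\in\R^\Omega$, consider the energy
\begin{equation}\label{HPhi}
H_\Phi(n)=\sum_{x\in\Omega}\Phi_xn_x+\frac12\sum_{x\in\Omega}n_x(Gn)_x,
\qquad n\in\{0,1\}^\Omega ,
\end{equation}
with the single-particle energies $E=\Phi+Gn$. Let $\mathcal A\subset\R^\Omega$
be the set of all $\Phi$ for which some ground state has an $\ve$-soft site in
each $Q_a$.

\begin{lemma}\label{lvar}
For every $\Omega$ and every $\Phi\in\R^\Omega$,
\[
\PP\Big(\Phi+\sum_{a=1}^k\gamma_a\psi_a\in\mathcal A\Big)
\le C_k\prod_{a=1}^k(\ve r_a).
\]
\end{lemma}

\begin{proof}
For $t\in\R^k$ we write $H_t(n)=H_\Phi(n)+t\cdot\Pi(n)$, where
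$\Pi_a(n)=\sum_x\psi_a(x)n_x$. Fix a unit cube $I\subset\R^k$. It suffices to
prove the bound for the Lebesgue measure of
\[
T:=\Big\{t\in I:\ \Phi+\sum t_a\psi_a\in\mathcal A\Big\},
\]
since the maxima of the Gaussian density over the unit cubes are summable.

i) Let $n,n'$ be ground states for $t,t'\in I$, and $q=n'-n$. If $q_x>0$, then
\[
E_x\ge0\ge E_x'=E_x+\sum_a(t_a'-t_a)\psi_a(x)+(Gq)_x ,
\]
so $(Gq)_x\le Ck$. The same holds for $-q$. Hence $|V_q|\le Ck$ by Lemma
\ref{lconf}. The potential $\sum_xq_x/|z-x|$ differs from $V_q(z)$ by at most
$1/\dist(z,\Z^3)$. Averaging it over $Q_a$ and $Q_a'$, we obtain
\begin{equation}\label{cap}
|\Pi_a(n')-\Pi_a(n)|\le Ck\,r_a .
\end{equation}

ii) For each $t\in T$ choose a ground state $n$ and $\ve$-soft sites
$x_a\in Q_a$. We divide $T$ into classes according to the numbers $n_{x_a}$ and
$\lfloor16k\,\Pi_a(n)\rfloor$, $a=1,\dots,k$. By \eqref{cap}, there are at most
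$C_k\prod r_a$ classes.

Let $t,t'$ belong to one class, with the ground states $n,n'$. Put $u=t'-t$, and
choose $a$ with $|u_a|=|u|_\infty$. The sign $\sigma=1-2n_{x_a}$ is common to
the class. Interchanging $t$ and $t'$ if necessary, we may assume that
$\sigma u_a\le0$. We use $n+\sigma\delta_{x_a}$ as a trial state for $t'$, and
$n'$ as a trial state for $t$:
\begin{align*}
H_{t'}(n')&\le H_t(n)+\ve+u\cdot\Pi(n)+\sigma\sum_bu_b\psi_b(x_a),\\
H_t(n)&\le H_{t'}(n')-u\cdot\Pi(n').
\end{align*}
Adding these inequalities and using \eqref{psi}, we get
\[
\Big(\frac14-\frac1{16}\Big)|u|_\infty
\le\ve+u\cdot(\Pi(n)-\Pi(n'))\le\ve+\frac1{16}|u|_\infty .
\]
Thus $|u|_\infty\le8\ve$, and each class has outer measure at most $(8\ve)^k$.
\end{proof}

\section{Coins and Gaussian noise}

To apply Lemma \ref{lvar}, we must find the summand $\sum\gamma_a\psi_a$ in the
disorder. Frozen charges supply only discrete variables. Here we show how to
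turn them into continuous ones.

\subsection{Smoothing of the coins}

All random vectors in this section take values in $\R^\Omega$, where
$\Omega\subset\Z^3$ is any finite set. A {\it coin} is a variable uniformly
distributed on $\{0,1\}$. A {\it white noise} is a vector of independent centred
Gaussian variables with a common variance. We write $d(X,Z)$ for the total
variation distance between the laws of $X$ and $Z$. The parameter $s$ is always
a large power of $2$.

\begin{defin}
A random vector $X$ {\it contains $Z$ up to $\delta$} if $d(X,X'+Z)\le\delta$
for some $X'$ independent of $Z$.
\end{defin}

This relation is transitive, and the errors add up. It persists if an
independent vector is added to $X$, or to both $X$ and $Z$. For a fixed law of
$Z$, it may be verified conditionally on any auxiliary variable.

For a centred Gaussian vector $\zeta=\sum_l\gamma_lf_l$, the Cameron--Martin
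norm is
\[
|v|_\zeta:=\inf\Big\{\Big(\sum a_l^2\Big)^{1/2}:\ v=\sum a_lf_l\Big\}.
\]
We use three standard properties. First, $d(\zeta,\zeta+v)\le|v|_\zeta$. Second,
if $|v|_\zeta\le1$, then $\zeta$ contains $\gamma v$ exactly. Third,
$|v+v'|_{\zeta+\zeta'}\le|v|_\zeta+|v'|_{\zeta'}$ for independent $\zeta$ and
$\zeta'$.

\begin{lemma}\label{lsmooth}
Let $J$ be a finite set, and
\[
X_j=\zeta_j+\sum_{i=1}^{s^7}\tau_{ji}v_{ji},\qquad j\in J .
\]
Here $\tau_{ji}$ are coins, $\zeta_j$ and $\zeta$ are centred Gaussian vectors,
and all of them are independent. Suppose that the nonrandom vectors $v_{ji}$ and
$v_j$ satisfy
\begin{equation}\label{small}
|v_{ji}-v_j|_{\zeta_j}\le s^{-4},\qquad |v_j|_\zeta\le s^{-1}.
\end{equation}
Then $\zeta+\sum_jX_j$ contains $\zeta+s\sum_j\gamma_jv_j$ up to
$C|J|e^{-s^2/2}$, where the $\gamma_j$ are independent of $\zeta$.
\end{lemma}

The point is that one vector $\zeta$ serves all $j$ and is not used up.

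\begin{proof}
i) Each $X_j$ has the law of a sum of $s^2$ independent pieces of the form
\[
X=\zeta'+\sum_{i=1}^{s^5}\tau_iv_i',\qquad |v_i'-v_j|_{\zeta'}\le s^{-3},
\]
where $\zeta'$ is distributed as $\zeta_j/s$. Choose an index $I$ uniformly
among the zeros of $\tau$, if there are any, and change $\tau_I$ to $1$. The new
vector $\tau^+$ is exchangeable, so $d(\tau^+,\tau)$ equals the distance between
the sums of the coordinates. This is at most the largest binomial probability,
hence at most $s^{-5/2}$. The change replaces $X$ by $X+v_I'$. Conditioning on
$\tau$ and $I$, we can replace $v_I'$ by $v_j$ with an error $s^{-3}$. Therefore
\[
d(X,X+v_j)\le s^{-5/2}+s^{-3}+2^{-s^5}\le\frac1{4s^2}.
\]

ii) By gluing optimal couplings, we construct a chain of vectors $X^{(m)}$,
$|m|\le s^2$, each with the law of $X$. With probability at least $1/2$ the
chain is {\it exact}, that is, $X^{(m)}=X^{(0)}+mv_j$ for all $m$. Let the index
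$m$ be chosen independently, with weights proportional to $e^{-m^2/(2s^2)}$.
Then $X^{(m)}$ still has the law of $X$.

We do this independently for all $s^2$ pieces. Except with probability
$2^{-s^2}$, some chain is exact. Let $m_j$ be the index chosen in the first
exact chain. It is independent of the chains and of the remaining indices. Hence
$X_j$ contains $m_jv_j$ up to $2^{-s^2}$. We remove the restriction
$|m_j|\le s^2$ with a further error $Ce^{-s^2/2}$.

iii) By the Poisson summation formula, the density of $m_j+s\gamma'$ at $t$ is
proportional to
\[
e^{-t^2/(4s^2)}\sum_{m\in\Z}e^{-(m-t/2)^2/s^2}
=s\sqrt\pi\,e^{-t^2/(4s^2)}\big(1+O(e^{-\pi^2s^2})\big).
\]
So $d(m_j+s\gamma',\,s\gamma_j+s\gamma')\le Ce^{-\pi^2s^2}$. By \eqref{small},
$\zeta$ contains $s\gamma'v_j$ for each single $j$. Hence in
$\zeta+\sum m_jv_j$ we can replace $m_j$ by $s\gamma_j$, one index at a time,
with this error at each step.
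\end{proof}

\subsection{Splitting of the white noise}

The next lemma provides the vectors $\zeta_j$.

\begin{lemma}\label{lsplit}
Let a cube of side $R\le e^s$ be divided into cubes $P$ of side $\lambda$ with
centres $x_P$. Then a white noise of variance at least $s^{-2}/6$ contains a sum
of independent Gaussian vectors $\zeta_P$ such that
\begin{equation}\label{split}
|f|_{\zeta_P}\le Cs^2\lambda^{-1/2}\qquad\mbox{whenever}\quad
|f(x)|\le\frac{\lambda}{(\lambda+|x-x_P|)^3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_P$ have independent coordinates with the variances
\[
\sigma_P^2(x)=cs^{-3}\lambda^3\big(\lambda+\min(|x-x_P|,R)\big)^{-3}.
\]
Then $\sum_P\sigma_P^2(x)\le Ccs^{-3}(1+\log R)\le s^{-2}/6$ if $c$ is small.
Further,
\[
|f|^2_{\zeta_P}=\sum_xf(x)^2/\sigma_P^2(x)
\le Cs^3\lambda^{-1}(1+\log R)\le Cs^4\lambda^{-1}.\qedhere
\]
\end{proof}

\subsection{The Gaussian polarization}

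Let $\cQ$ be a cube whose side lies between $s^{100}$ and $e^s$. We divide it
into {\it $s$-blocks} $P$ of side $\lambda=s^{25}$, and each block into $s^9$
{\it $s$-cells} $\Delta$ of side $s^{22}$. We assign a direction $i\in\{1,2,3\}$
to each cell, so that every block has at least $s^9/4$ cells of each direction.
Let $y_\Delta$ be the centre of the cell, and put
\[
q_\Delta=\delta_{y_\Delta}-\delta_{y_\Delta+\e_i},\qquad
v_\Delta=\one_{\Z^3\setminus\Delta}\,Gq_\Delta .
\]
A family of cells is {\it rich} if it includes at least $s^7$ cells of each
direction in each block.

An {\it edge} of direction $i$ is a pair $e=(P,P+\lambda\e_i)$ of blocks in
$\cQ$. We set
\[
v_e=\frac{\Gamma_P-\Gamma_{P+\lambda\e_i}}{\lambda},\qquad
\Xi=s\sum_e\gamma_ev_e .
\]
For a cube $S\subset\cQ$, let $\Xi_S$ be the part of this sum over the edges
inside $S$. Denote by $\chi_i(x)=-x_i/|x|^3$ the potential of a point dipole.
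Taylor's formula gives
\begin{equation}\label{ve}
|v_e(x)|\le\frac C{(\lambda+|x-x_P|)^2},\qquad
|v_e(x)-\chi_i(x-x_P)|\le\frac{C\lambda}{|x-x_P|^3},
\end{equation}
where the second bound holds for $|x-x_P|\ge10\lambda$.

\begin{lemma}\label{lpol}
i) Let $\cC$ be a rich family of cells. Let $\zeta$ be a white noise of variance
$s^{-2}$, and let $\tau_\Delta$ be coins, all independent. Then
$\zeta+\sum_{\Delta\in\cC}\tau_\Delta v_\Delta$ contains $\zeta'+\Xi$ up to
$e^{-s^2/3}$. Here $\zeta'$ is a white noise of variance $s^{-2}/2$ independent
of $\Xi$.
\smallskip\\
ii) If the cubes $Q,Q'\subset S$ have sides at least $s^{100}$, then
\begin{equation}\label{flow}
|\Gamma_Q-\Gamma_{Q'}|_{\Xi_S}\le Cs^{-13}.
\end{equation}
\end{lemma}

\begin{proof}
i) We split $\zeta$ into $\zeta'$ and three white noises of variance $s^{-2}/6$,
one for each direction. Applying Lemma \ref{lsplit} to the last three, we obtain
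independent vectors $\zeta_e$ for all edges $e=(P,P+\lambda\e_i)$. Let
$\Delta\subset P$ have the direction $i$. Then $|v_\Delta|\le Cs^6\lambda^{-2}$,
and $v_\Delta$ satisfies the second bound in \eqref{ve}. Hence
\[
|v_\Delta(x)-v_e(x)|\le Cs^6\lambda(\lambda+|x-x_P|)^{-3}.
\]
By \eqref{split}, $|v_\Delta-v_e|_{\zeta_e}\le Cs^8\lambda^{-1/2}\le s^{-4}$.
By \eqref{ve}, $|v_e|_{\zeta'}\le Cs\lambda^{-1/2}\le s^{-1}$. The last bound is
where we use the neutrality of the dipoles, cf.\ \eqref{IR}. Now Lemma
\ref{lsmooth} applies, with $J$ the set of edges and $|J|\le3e^{3s}$.

ii) Let $\hat Q\subset S$ be the cube of twice the side which contains $Q$.
Suppose that it consists of $m^3$ blocks, so that $m\ge s^{75}$. Then
\[
\Gamma_Q-\Gamma_{\hat Q}=\sum_{P\subset\hat Q}a_P\Gamma_P,\qquad
\sum a_P=0,\qquad\sum a_P^2\le Cm^{-3}.
\]
The spectral gap of the graph Laplacian on $\{1,\dots,m\}^3$ is at least
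$cm^{-2}$. Hence $a$ is the divergence of a flow $\vartheta$ on the edges inside
$\hat Q$, with $\sum\vartheta_e^2\le C/m$. So
$\Gamma_Q-\Gamma_{\hat Q}=\lambda\sum\vartheta_ev_e$ has the norm at most
$C\lambda s^{-1}m^{-1/2}$. Summing this geometric progression over the chains of
cubes from $Q$ to $S$ and from $Q'$ to $S$, we obtain \eqref{flow}.
\end{proof}

\section{Frozen charges}

Now we find the coins inside the Gaussian levels. Choose $B\ge1$ such that
\begin{equation}\label{B}
\PP(\|f\|_y>B)\le1/100
\end{equation}
for all $y$ and every white noise $f$ of variance at most $W^2$. We fix $A$ from
Lemma \ref{lfreeze} with
\[
B_*=M+3B+5 .
\]
We say that a field $\omega$ {\it holds} a trap $q$ with base $y$ in the state
$\iota$, with the error $B'$, if $\|\omega-(-1)^\iota Aq\|_y\le B'$.

We will use two consequences of the Gaussian tail bound. Let $\cQ$ have side at
most $e^s$. First, a white noise $\zeta$ of variance $s^{-2}$ satisfies
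\begin{equation}\label{zeta}
\PP\big(\|\zeta\|_y\le1\mbox{ for all }y\in\cQ\big)\ge1-e^{-s^2/3}.
\end{equation}
Second, call a field $f$ {\it tame} if $|f_x|\le|x-y|$ whenever $y\in\cQ$ and
$|x-y|\ge s^2$. A white noise of variance at most $W^2$ is tame except with
probability $e^{-s^3}$.

\subsection{Switches}

\begin{lemma}\label{lswitch}
Let $D$ be a finite set, $q$ a trap in $D$ with base $y$, and $u\in[-1,1]^D$.
Let $W^2/9\le\sigma^2\le W^2$. Then there are two coupled white noises
$\omega^0,\omega^1$ of variance $\sigma^2$ on $D$, and an event of probability
at least $c\exp(-C\sum u_x^2)$, on which
\begin{equation}\label{switch}
\omega^0=\eta+Aq,\qquad\omega^1=\eta-Aq+u,\qquad\|\eta\|_y\le B .
\end{equation}
Given this event, the law of $\eta$ is at most twice the law of the white noise.
\end{lemma}

We call this pair a {\it switch}, and say that it {\it works} on the event in
question.

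\begin{proof}
Let $F$ be the density of the white noise. Put $a^0=Aq$ and $a^1=u-Aq$. Let
$\mathcal E$ be the set of $\eta$ such that $\|\eta\|_y\le B$ and
$\langle\eta,a^\iota\rangle\le2\sigma\|a^\iota\|_{\ell^2}$ for $\iota=0,1$. Its
probability is at least $1/2$. On $\mathcal E$ we have
$F(\eta+a^\iota)\ge pF(\eta)$, where $p=c\exp(-C\sum u_x^2)$.

Consider the image of the measure $p\one_{\mathcal E}F\,d\eta$ under the map
$\eta\mapsto(\eta+a^0,\eta+a^1)$. Both its marginals are bounded by $F\,d\eta$.
We complete it to a coupling by adding the normalized product of the two
remainders.
\end{proof}

\subsection{Frozen dipoles}

Let $\cQ$ be as in Section 3.3, and let $\Omega\supset\cQ$ be finite. In the
$s$-cells $\Delta\subset\cQ$ we take independent switches with $q=q_\Delta$ and
$u=-\one_\Delta Gq_\Delta$. On $\Omega\setminus\cQ$ we take one more independent
white noise, common to both states. This gives two white noises
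$\alpha^0,\alpha^1$ on $\Omega$. We call this pair, together with the list of
working switches, an {\it $s$-array}.

For $\tau=(\tau_\Delta)$, let $\alpha[\tau]$ be equal to $\alpha^{\tau_\Delta}$
on each $\Delta$, and to the common noise elsewhere. It is a white noise for
every fixed $\tau$. If the switch in $\Delta$ works, then
\begin{equation}\label{dip}
\one_\Delta(\alpha^1-\alpha^0)+Gq_\Delta=v_\Delta
\qquad\mbox{outside the support of }q_\Delta .
\end{equation}

Let $f_1,f_2,f_3$ be further fields on $\Omega$. We call a cell {\it good} if
its switch works and
\[
\|\one_{\Omega\setminus\Delta}\alpha^\iota\|_{y_\Delta}\le1\quad(\iota=0,1),
\qquad\|f_l\|_{y_\Delta}\le B\quad(l=1,2,3).
\]
For a good cell and every $\tau$, the field $\alpha[\tau]$ holds $q_\Delta$ in
the state $\tau_\Delta$ with the error $B+1$.

\begin{lemma}\label{lrich}
Let each $f_l$ be a white noise of variance at most $W^2$ which is independent
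of the array. Their joint law may be arbitrary and may depend on the array. Then
the good cells form a rich family, except with probability $e^{-s^2}$.
\end{lemma}

\begin{proof}
Since $q_\Delta$ is neutral, $\sum_x(Gq_\Delta)_x^2\le C$. So the switches work
independently with probability at least $c$. Fix a block and a direction. Except
with probability $e^{-cs^9}$, we can select $2s^7$ working switches among the
corresponding cells.

Condition on the array and fix $l$. By \eqref{B}, the independent events
$\|\one_\Delta f_l\|_{y_\Delta}>B$ occur for at most one tenth of the selected
cells, except with probability $e^{-cs^7}$. After discarding these cells for
$l=1,2,3$, more than $s^7$ remain. They are good if the five fields
$\alpha^\iota,f_l$ are tame. It remains to sum over at most $3e^{3s}$ blocks and
directions.
\end{proof}

\subsection{Smeared charges}

By \eqref{flow}, a unit charge is accessible to the Gaussian polarization once
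it is smeared over the length $s^{100}$. Lemma \ref{lswitch} smears it this far
only with probability $\exp(-Cs^{100})$, which is too small for a region of side
$e^s$. We improve this probability by using dipoles on a second, much smaller
scale. Put
\[
\rho=s^{100},\qquad\ell=\rho^{12}.
\]
A {\it box} is a cube $D$ of side $\ell$. We denote its centre by $y_D$, and set
$Q_D=y_D+[0,\rho)^3$.

\begin{lemma}\label{lbox}
Let $f_1,f_2$ be white noises of variance at most $W^2$ on a box $D$, with any
joint law. Let $W^2/3\le\sigma^2\le W^2$. From $f_1,f_2$ and new independent
random variables one can construct fields $\beta^0,\beta^1$ on $D$ with the
following properties. Given $f_1,f_2$, each $\beta^\iota$ is a white noise of
variance $\sigma^2$. With probability at least $\exp(-C(\log s)^{100})$ the box
{\rm works}, which means that there is a family of disjoint traps in $Q_D$ such
that:
\smallskip\\
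i) Each $\beta^\iota$ holds every trap in some state with the error $2B+4$, and
$\|f_l\|_y\le B$ at every base $y$.
\smallskip\\
ii) Let $\xi^\iota$ be the corresponding occupation numbers of the traps, and
$\xi_D=\xi^1-\xi^0$. Then $\xi_D$ has the total charge one, and
\begin{equation}\label{mono}
\beta^1-\beta^0+G\xi_D=\Gamma_{Q_D}\qquad\mbox{on $D$ outside the traps}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s_0$ be a power of $2$ between $100\log s$ and $200\log s$. Then
$s_0^{100}\le\rho\le e^{s_0}$, so the preceding constructions apply to the cube
$Q_D$ with the parameter $s_0$ and with $\Omega=D$. Write $y=y_D$ and
$Q^0=y+[0,s_0^{100})^3$.

We take two objects of variance $(\sigma^2-s_0^{-2})/2$, independent of each
other and of $f_1,f_2$. The first is an $s_0$-array $\tilde\alpha$ in $Q_D$. The
second is a switch $(\omega^0,\omega^1)$ on $D$ with
\[
q=\delta_y,\qquad u=\Gamma_{Q^0}-G\delta_y .
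\]
Here $\sum u_x^2\le Cs_0^{100}$, so this switch works with probability at least
$\exp(-Cs_0^{100})$. If it works, let $\cC$ be the family of good $s_0$-cells
with respect to $f_1$, $f_2$ and the field $f_3=\eta$ from \eqref{switch}. By
Lemmas \ref{lswitch} and \ref{lrich}, $\cC$ is rich with conditional probability
at least $1-2e^{-s_0^2}$.

Let $\tau$ be independent coins for all $s_0$-cells, and let $\zeta$ be an
independent white noise of variance $s_0^{-2}$ on $D$. For a fixed rich $\cC$,
put $X=\zeta+\sum_{\Delta\in\cC}\tau_\Delta v_\Delta$. Lemma \ref{lpol} gives
\[
d(X,\ X+\Gamma_{Q_D}-\Gamma_{Q^0})\le2e^{-s_0^2/3}+Cs_0^{-13}\le1/10 .
\]
So we can couple two copies $(\tau^0,\zeta^0)$ and $(\tau^1,\zeta^1)$ of
$(\tau,\zeta)$ in such a way that the coins outside $\cC$ coincide, and
\begin{equation}\label{X}
X^1-X^0=\Gamma_{Q_D}-\Gamma_{Q^0}
\end{equation}
with probability at least $9/10$. If the switch does not work or $\cC$ is not
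rich, we take equal copies. In all cases we set
\[
\beta^\iota=\omega^\iota+\tilde\alpha[\tau^\iota]+\zeta^\iota .
\]
Each copy $(\tau^\iota,\zeta^\iota)$, taken alone, is independent of $f_1,f_2$,
the array and the switch. Hence $\beta^\iota$ has the required conditional law.

We declare that the box works if the switch works, $\cC$ is rich, \eqref{X}
holds, and the following two conditions are met:
\[
\|f\|_y\le B\ \mbox{ for }f=f_1,f_2,\tilde\alpha^0,\tilde\alpha^1;\qquad
\|\zeta^\iota\|_z\le1\ \mbox{ for }z\in Q_D,\ \iota=0,1 .
\]
Given that the switch works, this has probability at least $1/2$ by \eqref{B}
and \eqref{zeta}.

The traps are $\delta_y$ and $q_\Delta$, $\Delta\in\cC$. The field $\beta^\iota$
holds $\delta_y$ in the state $\iota$ with the error $(B+1)+B+1$. Further,
$\|\omega^\iota\|_{y_\Delta}\le B+2$ because $|y-y_\Delta|\ge A$. So
$\beta^\iota$ holds $q_\Delta$ in the state $\tau^\iota_\Delta$ with the error
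$(B+2)+(B+1)+1$. This proves i). Finally,
\[
\xi_D=\delta_y+\sum_{\Delta\in\cC}(\tau^1_\Delta-\tau^0_\Delta)q_\Delta .
\]
By \eqref{switch} and \eqref{dip}, the left-hand side of \eqref{mono} equals
$\Gamma_{Q^0}+X^1-X^0$. Now \eqref{mono} follows from \eqref{X}.
\end{proof}

For a working box we define
\begin{equation}\label{vD}
v_D:=\Gamma_{Q_D}\ \mbox{ on }D,\qquad v_D:=G\xi_D\ \mbox{ outside }D .
\end{equation}

\subsection{The effective potential}

Here we prove Proposition \ref{pmain}. Let $s$ be a power of $2$ between
$\log R$ and $2\log R$. Let $b$ be a power of $2$ between $R^{1/20}$ and
$2R^{1/20}$. The cubes $S\subset\cQ$ of side $b$ will be called {\it districts}.
For large $R$ we have $\lambda<\rho<\ell<b<r_a$. All exceptional probabilities
below are at most $e^{-s^2/4}$, so their sum is less than $R^{-20}$.
\medskip

\noindent{\it Step 1. Representation of the levels.}
We use the variance $(W^2-s^{-2})/2$ in the following two constructions. First,
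take an $s$-array $\alpha$ in $\cQ$, with $\Omega=\Lambda$. Second, apply Lemma
\ref{lbox} independently in each box $D\subset\cQ$, with $f_1,f_2$ equal to the
restrictions of $\alpha^0,\alpha^1$ to $D$. Extend the resulting fields
$\beta^0,\beta^1$ to $\Lambda\setminus\cQ$ by a common independent white noise.

Take new independent coins $\tau_\Delta$ and $\tau_D$ for all $s$-cells and
boxes, and an independent white noise $\zeta$ of variance $s^{-2}$. Let
$\beta[\tau]$ be equal to $\beta^{\tau_D}$ on each $D$. Given the array and the
coins, it is a white noise. Hence
\[
\phi=\bar\phi+\alpha[\tau]+\beta[\tau]+\zeta
\]
has the law \eqref{cond}.

Let $\cC$ be the family of good $s$-cells with respect to $f_1=\beta^0$ and
$f_2=f_3=\beta^1$. Outside an exceptional event we have the following:
\begin{itemize}
\item[a)] the family $\cC$ is rich;
\item[b)] the fields $\alpha^0,\alpha^1,\beta^0,\beta^1$ are tame;
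\item[c)] each district includes at least $s^8$ working boxes.
\end{itemize}
Indeed, a) is Lemma \ref{lrich}. For c), note that the boxes work independently,
with probability at least $\exp(-C(\log s)^{100})=R^{-o(1)}$, while a district
consists of $R^{3/20-o(1)}$ boxes.

From now on we assume a)--c), and condition on everything except $\zeta$ and the
coins of the good cells and working boxes.
\medskip

\noindent{\it Step 2. Removal of the traps.}
Let $Y$ be the union of the supports of the traps of all good $s$-cells and all
working boxes. These supports are disjoint, since their bases are the centres of
$s$-cells, $s_0$-cells and boxes. Suppose that the event in \eqref{zeta} occurs.
By b), the definition of $\cC$, and Lemma \ref{lbox} i), the field $\phi$ holds
each trap in the state prescribed by its coin. The error is at most
$M+B+(2B+4)+1=B_*$.

By Lemma \ref{lfreeze}, the ground state on $Y$ is then a known function $\xi$
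of the coins, and $Y$ includes no $\ve$-soft site. On $\Omega:=\Lambda\setminus
Y$ the ground state minimizes \eqref{HPhi} with the effective potential
\[
\Phi=\phi+G(\xi-K\one_\Lambda),
\]
and it has the same single-particle energies. So it suffices to estimate
$\PP(\Phi\in\mathcal A)$. We define $\Phi$ by this formula for all values of
$\zeta$. By \eqref{dip}, \eqref{mono} and \eqref{vD}, we have on $\Omega$
\[
\Phi=\Phi_0+\zeta+\sum_{\Delta\in\cC}\tau_\Delta v_\Delta+\sum_D\tau_Dv_D .
\]
Here $\Phi_0$ is nonrandom under our conditioning, and $D$ runs over the working
boxes. By Lemma \ref{lpol} i), $\Phi$ contains, up to $e^{-s^2/3}$, the vector
\begin{equation}\label{Phi1}
\zeta'+\Xi+\sum_D\tau_Dv_D .
\end{equation}

\noindent{\it Step 3. The potential of a box.}
We write $\Xi=(\Xi'+\Xi'')/\sqrt2$ with independent copies $\Xi',\Xi''$. Applying
Lemma \ref{lsplit} to $\zeta'$, with $\ell$ in place of $\lambda$, we obtain
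independent vectors $\zeta_D$. For each district we put
\[
\zeta_S:=\Xi_S''/\sqrt2+\sum_{D\subset S}\zeta_D .
\]
These vectors are independent of each other and of $\Xi'$. We claim that
\begin{equation}\label{claim}
|v_D-\Gamma_S|_{\zeta_S}\le Cs^{-13}\qquad\mbox{for every working box }
D\subset S .
\end{equation}

By \eqref{flow}, it suffices to estimate $v_D-\Gamma_{Q_D}$. This function
vanishes on $D$. Outside $D$ it is the potential of a neutral charge in $Q_D$
with the total variation at most $\rho^3+1$. Hence
\[
v_D(x)-\Gamma_{Q_D}(x)=\sum_ip_i\chi_i(x-y_D)+O(\rho^5|x-y_D|^{-3}),
\qquad x\notin D,
\]
where $|p_i|\le C\rho^4$. Let $\bar v_i$ be the mean of $v_e$ over the edges of
direction $i$ inside $D$. By \eqref{ve}, $|\bar v_i|\le C\ell^{-2}$ everywhere,
and
\[
\bar v_i(x)=\chi_i(x-y_D)+O(\ell|x-y_D|^{-3}),\qquad|x-y_D|\ge2\ell .
\]
Therefore $v_D-\Gamma_{Q_D}=\sum_ip_i\bar v_i+f$, where
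$|f(x)|\le C\rho^5\ell(\ell+|x-y_D|)^{-3}$. Now
\[
|p_i\bar v_i|_{\Xi_S''}\le C\rho^4(\lambda/\ell)^{3/2},\qquad
|f|_{\zeta_D}\le C\rho^5s^2\ell^{-1/2}.
\]
Both bounds are less than $s^{-13}$ because $\ell=\rho^{12}$. This proves
\eqref{claim}.
\medskip

\noindent{\it Step 4. Neutral pairs of boxes.}
To each district $S\subset Q_a$ we associate its translate
$S'=S\pm5r_a\e_1\subset Q_a'$. We match $s^8$ working boxes $D\subset S$ with
$s^8$ working boxes $D'\subset S'$, and condition on the sums
$\tau_D+\tau_{D'}$. If such a sum equals one, then $\tau_D$ is still a coin, and
\[
\tau_Dv_D+\tau_{D'}v_{D'}=v_{D'}+\tau_D(v_D-v_{D'}).
\]
Outside an exceptional event, there are at least $s^7$ such pairs for every $S$.

We apply Lemma \ref{lsmooth}, where $J$ is the set of districts in
$\bigcup_aQ_a$, and
\[
v_j=\Gamma_S-\Gamma_{S'},\qquad v_{ji}=v_D-v_{D'},\qquad
\zeta_j=\zeta_S+\zeta_{S'} .
\]
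The role of the common vector $\zeta$ is played by $\Xi'/\sqrt2$. The first
condition in \eqref{small} holds by \eqref{claim}. The second holds by
\eqref{flow}, applied inside $\c Q$. Thus \eqref{Phi1} contains, up to
$e^{-s^2/4}$, the sum of the independent vectors
\[
Z_a=s\sum_{S\subset Q_a}\gamma_S(\Gamma_S-\Gamma_{S'}),\qquad a=1,\dots,k .
\]
The function $\psi_a$ equals $r_a$ times the mean of $\Gamma_S-\Gamma_{S'}$ over
the $(r_a/b)^3$ districts in $Q_a$. Hence
\[
|\psi_a|_{Z_a}\le s^{-1}r_a(b/r_a)^{3/2}\le b^{3/2}R^{-1/6}\le1,
\]
and $Z_a$ contains $\gamma_a\psi_a$.

We conclude that $\Phi$ is close in total variation to
$\Phi'+\sum\gamma_a\psi_a$, where $\Phi'$ is independent of
$\gamma_1,\dots,\gamma_k$. Lemma \ref{lvar}, applied for fixed $\Phi'$, gives
\eqref{prod}. Proposition \ref{pmain} is proved.\qed

\section{The density of states}

\subsection{Monotonicity}

Fix a configuration $n$, and introduce the coordinates
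\[
w_x=(1-2n_x)(\phi_x+h_x(n)).
\]
This change of variables preserves the Lebesgue measure. By \eqref{exc}, $n$ is
a ground state if and only if $w\in\mathcal G_n$, where
\[
\mathcal G_n:=\Big\{w:\ \sum_xw_x|q_x|+\frac12\sum_xq_x(Gq)_x\ge0
\ \mbox{ whenever }n+q\in\{0,1\}^\Lambda\Big\}.
\]
In this case $w_x=|E_x|$. Thus the pair $(n,w)$ has the density
\begin{equation}\label{dens}
\one_{\mathcal G_n}(w)\prod_xF(\phi_x-\bar\phi_x),
\end{equation}
where $F$ is now the density of $W\gamma$. The first factor is nondecreasing in
each $w_x$. The second varies slowly: for large $r$,
\begin{equation}\label{slow}
F(t)\le2F(t')\qquad\mbox{if}\quad|t|\le\sqrt r,\quad|t-t'|\le1/r .
\end{equation}

\begin{lemma}\label{lthin}
Let $Q\subset\Lambda$ be a cube with a large side $r$. Let $0<\theta<1$, let
$\nu'>0$, and let $j\ge1$ be an integer. Then
\[
\PP\big(N(Q,\theta/r)\ge j,\ N(Q,1/r)\le\nu'\big)
\le\Big(\frac{6\theta\nu'}j\Big)^j+2r^3e^{-r/(2W^2)} .
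\]
\end{lemma}

\begin{proof}
The last term bounds the probability that $|\phi_x-\bar\phi_x|>\sqrt r$ for some
$x\in Q$. Fix a set $J\subset Q$ of $j$ sites. Let $\mathcal E_J$ be the event
that this does not happen, that all sites of $J$ are $\theta/r$-soft, and that
$N(Q,1/r)\le\nu'$.

We map $\mathcal E_J$ by replacing $w_x$ with $w_x/\theta$ for $x\in J$, keeping
$n$ fixed. This map preserves the condition $w\in\mathcal G_n$ and the set of
$1/r$-soft sites. Its Jacobian is $\theta^{-j}$. By \eqref{slow}, it decreases
the density \eqref{dens} at most by the factor $2^j$. Hence
\[
\PP(\mathcal E_J)\le(2\theta)^j\,
\PP\big(\mbox{all sites of $J$ are $1/r$-soft},\ N(Q,1/r)\le\nu'\big).
\]
The sum over $J$ is at most
$(2\theta)^j\binom{\lfloor\nu'\rfloor}j\le(6\theta\nu'/j)^j$.
\end{proof}

\begin{lemma}\label{ldens}
The density $p_x$ of $E_x$ satisfies $p_x\le\max F$. Moreover, for large $r$,
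\[
p_x(E)\le4r\,\PP(|E_x|\le1/r)+F(\sqrt r),\qquad|E|\le1/(2r).
\]
\end{lemma}

\begin{proof}
The sign of $E$ determines $n_x$. We obtain $p_x(E)$ from \eqref{dens} by
setting $w_x=|E|$, integrating over the other $w_y$, and summing over all $n$
with this value of $n_x$. If the factor $F(\phi_x-\bar\phi_x)$ is omitted, then
the result is at most one. Indeed, for almost all $(\phi_y)_{y\ne x}$ only one
configuration minimizes the energy at the given $n_x$, and it does not depend on
$\phi_x$. This gives the first bound.

The same observation shows that the region $|\phi_x-\bar\phi_x|>\sqrt r$
contributes at most $F(\sqrt r)$. In the remaining region we increase $w_x$ to
any value in $[1/(2r),1/r]$ and use \eqref{slow}. Averaging over this value
gives the second bound.
\end{proof}

\subsection{Distribution of the soft sites}

\begin{lemma}\label{lcubes}
There are absolute constants $M_0$ and $C$ with the following property. Let $R$
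and $L$ be large, and let $\cQ$ be an interior cube of side $R$. Let $m$ be a
power of $2$ with $2\le m\le R^{1/20}$, and $r=R/m^{10}$. Then, except with
probability $Cm^{-360}$, at most $M_0m^3$ cubes of side $r$ in $\cQ$ contain a
$1/R$-soft site.
\end{lemma}

\begin{proof}
Put $k=400$ and $M_0=8\cdot18^{3k}$. If the conclusion fails, then some cube of
side $R/m$ includes more than $M_0$ such cubes of side $r$. Taking one of the
eight parity classes, we find in it a set $T_1$ of more than $18^{3k}$ soft
sites at mutual distances at least $r$.

Any set of diameter $\delta$ can be divided into $18^3$ parts of diameter at
most $\delta/10$. Choosing the most numerous part repeatedly, we obtain sets
$T_1\supset\dots\supset T_{k+1}$, each with at least two points. Their diameters
satisfy $\delta_{a+1}\le\delta_a/10$. Choose $x_0\in T_{k+1}$, and then
$x_a\in T_a$ with $d_a:=|x_a-x_0|\ge\delta_a/2$ for $a=1,\dots,k$. Then
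\[
r\le d_a\le\sqrt3R/m,\qquad d_{a+1}\le d_a/5 .
\]
Let $Q_a$ be the cube containing $x_a$ whose side satisfies
$d_a/(200k)<r_a\le d_a/(100k)$. For $a<b$ we have $|x_a-x_b|\ge4d_a/5$, so these
cubes are separated. Since $r\ge R^{1/2}$, their sides satisfy the condition of
Proposition \ref{pmain}. Also $r_a\le R/m$.

For a given family $Q_1,\dots,Q_k$, the probability \eqref{prod} with $\ve=1/R$
is at most $C_km^{-k}+R^{-20}\le Cm^{-400}$. It remains to count the families.
There are $m^{30}$ choices for the cube of side $r$ containing $x_0$, and at
most $C\log m$ choices for each $r_a$. The cube $Q_a$ lies within the distance
$Cr_a$ of the chosen cube, which leaves at most $C$ choices for it. The total
probability is therefore at most $C(\log m)^{400}m^{-370}\le Cm^{-360}$.
\end{proof}

\subsection{Induction over scales}

Now we prove Theorem \ref{tmain}. Let
\[
\mathcal M(R):=\sup\ \nu^6\,\PP\big(N(\cQ,1/R)\ge\nu\big),
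\]
where the supremum is taken over $\nu\ge1$, all large $L$, and all interior
cubes $\cQ$ of side $R$. Obviously $\mathcal M(R)\le R^{18}$, and only
$\nu\le R^3$ matter. We will show that for large $R$
\begin{equation}\label{rec}
\mathcal M(R)\le C+\frac12\max_{\sqrt R\le r\le R/2}\mathcal M(r),
\end{equation}
with an absolute constant $C$.

We may assume that $\nu$ exceeds a suitable absolute constant. Let $m$ be the
largest power of $2$ with $m^{60}\le\nu$. Then $m\le R^{1/20}$, and the
exceptional probability in Lemma \ref{lcubes} is at most $C\nu^{-6}$. Outside
this exceptional event, $N(\cQ,1/R)\ge\nu$ implies that one of the $m^{30}$
cubes $Q$ of side $r=R/m^{10}$ satisfies
\[
N(Q,1/R)\ge j:=\Big\lceil\frac{\nu}{M_0m^3}\Big\rceil\ge\nu^{1/2}.
\]
We apply Lemma \ref{lthin} with $\theta=m^{-10}$ and $\nu'=\nu m^6$. Here
$6\theta\nu'/j\le6M_0/m\le1/2$. Hence
\[
\PP\big(N(\cQ,1/R)\ge\nu\big)\le C\nu^{-6}
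+m^{30}\Big[2^{-\sqrt\nu}+2r^3e^{-r/(2W^2)}
+\frac{\mathcal M(r)}{\nu^6m^{36}}\Big].
\]
Since $r\ge\sqrt R$ and $m^{60}\le\nu\le R^3$, the first two terms in the
brackets contribute at most $C\nu^{-6}$ for large $R$. The last one contributes
at most $\frac12\mathcal M(r)\nu^{-6}$. This proves \eqref{rec}.

By induction, \eqref{rec} shows that $\mathcal M$ is bounded. Passing to the
upper limit in \eqref{rec}, we get $\limsup_{R\to\infty}\mathcal M(R)\le2C$.
Theorem \ref{tmain} i) is proved.
\medskip

To prove item ii), let $R$ be the largest power of $2$ such that
$\max(|E|,L^{-2/3})\le1/(2R)$. It is large if $L$ is large and $E_0$ is small.
By \eqref{tail}, for every interior cube $\cQ$ of side $R$,
\[
\sum_{x\in\cQ}\PP(|E_x|\le1/R)\le C .
\]
By Lemma \ref{ldens}, the mean of $p_x(E)$ over $\cQ$ is at most
\[
CR^{-2}+F(\sqrt R)\le CR^{-2}\le C(E^2+L^{-4/3}).
\]
The interior cubes of side $R$ cover all of $\Lambda$ except a fraction
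$CL^{-1/3}$ of the sites. For the remaining sites we use $p_x\le\max F$. This
gives \eqref{gap}, and Theorem \ref{tmain} is proved.\qed

\appendix
\section{The potential at a deep level}

Here we prove Lemma \ref{lfreeze}. The constants may depend on $K$ and $B_*$,
but not on $A$. Let $Y$ be the support of the trap. It suffices to show that
\begin{equation}\label{hb}
|h_x|\le C,\qquad x\in Y .
\end{equation}
Indeed, then $|E_x-(-1)^\iota Aq_x|\le C+2B_*$ on $Y$, and we can take
$A=C+2B_*+1$. The substitution $(n,K,\phi)\mapsto(1-n,1-K,-\phi)$ changes the
sign of $h$, so we need only the upper bound.

We use the confining potential of the ions in the ball $\mathcal B$ with centre
$y$ and radius $\varrho=L^{2/3}/2$. Let
\[
\kappa_z:=K\,\big|\mathcal B\cap(z+[-\tfrac12,\tfrac12]^3)\big|,\qquad
U:=G\kappa .
\]
Then $0\le\kappa\le K$, and $\kappa$ is supported in $\Lambda$.

\begin{lemma}
For large $L$ and all $x\in\Z^3$,
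\begin{equation}\label{U}
U_x-U_y\le C-c\min(|x-y|,\varrho)^2 .
\end{equation}
Moreover, $|U_x-U_y|\le C$ for $x\in Y$.
\end{lemma}

\begin{proof}
The potential of the uniformly charged ball equals
$2\pi K(\varrho^2-|x-y|^2/3)$ inside the ball, and it decreases outside. We
compare it with $U_x$ term by term.

A unit cube with centre $z$ which lies in $\mathcal B$ gives an error
$O((1+|x-z|)^{-4})$. This is because the linear Taylor term vanishes by
symmetry, and the quadratic one by symmetry and harmonicity. Each of the
$O(\varrho^2)$ unit cubes meeting $\partial\mathcal B$ gives an error
$O((1+|x-z|)^{-2})$. So the total error is $O(1)$ for $|x-y|\le\varrho/2$, and
$O(\varrho)$ for all $x$. Both assertions follow.
\end{proof}

Now put $\tilde q=(n-K+\kappa)\one_{\Lambda\setminus Y}$. Then $|\tilde q|\le1$
and $|G\tilde q-h-U|\le2$. If $\tilde q_x>0$, then $n_x=1$ and $x\notin Y$, so
\[
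h_x\le-\phi_x\le B_*(1+|x-y|).
\]
For such $x$, \eqref{U} gives
\[
(G\tilde q)_x\le U_y+C+B_*(1+|x-y|)-c\min(|x-y|,\varrho)^2\le U_y+C,
\]
because $c\varrho^2\ge B_*(1+2L)$ for large $L$. By Lemma \ref{lconf}, the bound
$G\tilde q\le U_y+C$ holds everywhere, with a new constant. Thus
$h_x\le U_y-U_x+C\le C$ on $Y$, and \eqref{hb} is proved.\qed

\end{document}
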